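\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{Definition}[theorem]{Definition}

\def\curl{\operatorname{curl}}
\def\div{\operatorname{div}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\begin{document}

\title[From rigid bodies in $2$d Euler to elasticity]{Incompressible elasticity as the limit of many rigid bodies in a two dimensional perfect fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ rigid discs with circulation which move freely in a two-dimensional incompressible perfect fluid of uniform vorticity, when $N\to\infty$ at fixed volume fraction.
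We prove that if the discs start near a smoothly deformed stable lattice, with well-prepared velocities, then the mixture behaves in the limit as a nonlinear incompressible elastic solid. Its stored energy is the kinetic energy of the flow between the discs.
The convergence is quantitative, and no collision occurs, as long as the limit solution is smooth and the deformed lattice is stable.
We verify the stability condition near the triangular lattice for all volume fractions below a positive constant.
Point vortices, with or without mass, are included; for them the result gives a nonlinear derivation of Tkachenko's elasticity of vortex lattices.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the collective motion of a large number of rigid discs in a two-dimensional incompressible perfect fluid of density $1$.
The system fills the torus $\T:=\R^2/\Lambda$, where $\Lambda$ is a lattice of covolume $1$.
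Let $\eps$ be the inverse of a positive integer. There are $N=\eps^{-2}$ discs, labelled by the points $X$ of $\Lambda_\eps:=\eps\Lambda/\Lambda$.
The disc $\mathcal S_X(t)$ is homogeneous, with radius $\eps r$, mass $\eps^2m>0$ and center $h_X(t)$. The centers are lifted to $\R^2$ so that $h_{X+\lambda}=h_X+\lambda$ for $\lambda\in\Lambda$.
The fluid domain is
$$\mathcal F(t):=\T\setminus\bigcup_{X\in\Lambda_\eps}\mathcal S_X(t).$$
The numbers $r$ and $m$ are fixed, so that the volume fraction $\pi r^2$ does not depend on $N$.
The equations of motion are:
\begin{subequations}\label{SYS}
\begin{alignat}{2}
\nonumber\textbf{Fluid equations:}\\
\partial_tu^\eps+(u^\eps\cdot\nabla)u^\eps+\nabla p^\eps&=0,\quad \div u^\eps=0&\quad&\text{in }\mathcal F(t),\\
\nonumber\textbf{Solids equations:}\\
\eps^2m\,h_X''&=-\int_{\partial\mathcal S_X(t)}p^\eps n\dd s&&\text{for }X\in\Lambda_\eps,\label{Newton}\\
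\nonumber\textbf{Boundary and flux conditions:}\\
u^\eps\cdot n&=h_X'\cdot n&&\text{on }\partial\mathcal S_X(t),\label{BC}\\
\int_\T u^\eps\dd x&=0.\label{flux}
\end{alignat}
\end{subequations}
Here $n$ is the unit normal pointing out of the discs, and $u^\eps$ is extended by $h_X'$ in $\mathcal S_X$. The spin of the discs is constant and plays no role.
As is customary for periodic suspensions, only $\nabla p^\eps$ is required to be periodic; the linear part of $p^\eps$ is the multiplier of \eqref{flux}.
We write $x^\perp:=(-x_2,x_1)$ and $\tau:=n^\perp$, and we consider the solutions such that
\begin{equation}\label{circ}
\int_{\partial\mathcal S_X}u^\eps\cdot\tau\dd s=\eps(1-\pi r^2)\ \text{ for all }X,\qquad \curl u^\eps=-\frac1\eps\ \text{ in }\mathcal F .
\end{equation}
These conditions are preserved in time, and the value of the uniform vorticity is imposed by Stokes' formula. It is the vorticity of an irrotational fluid seen from a frame rotating at the rate $1/(2\eps)$.
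The size of the circulations is the one for which the fluid swirls around each disc with a speed of order one.

We also allow $r=0$, with $m\geq0$. In this case \eqref{SYS}--\eqref{circ} is replaced by the point vortex system
\begin{equation}\label{PV}
\eps m\,h_X''=\Big(h_X'+\eps\sum_{\tilde X\neq X}\nabla^\perp G(h_X-h_{\tilde X})\Big)^\perp,\qquad u^\eps:=-\eps\sum_X\nabla^\perp G(\cdot-h_X),
\end{equation}
where $G$ is the Green function of the torus: $-\Delta G=\delta_0-1$ and $\int G=0$. For $m=0$ this is the Helmholtz--Kirchhoff system.

Some more notation is needed for the statement. For functions on $\Lambda_\eps$ we set
$$\Av f:=\eps^2\sum_{X\in\Lambda_\eps}f_X,\qquad\|f\|^2:=\Av|f|^2,\qquad D_\lambda f:=\frac{f_{\cdot+\eps\lambda}-f}{\eps}\quad(\lambda\in\Lambda),$$
and $Df:=(D_{\lambda_1}f,D_{\lambda_2}f)$ for a fixed basis $(\lambda_1,\lambda_2)$ of $\Lambda$.
For $r>0$, let $\mathcal V(h)$ be the kinetic energy of the divergence-free flow determined by \eqref{BC}, \eqref{flux} and \eqref{circ} when the discs are held at rest at the positions $h$. For $r=0$, let $\mathcal V(h):=\frac{\eps^2}2\sum_{X\neq\tilde X}G(h_X-h_{\tilde X})$. These definitions make sense on any flat torus of area $1$.

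\begin{Definition}\label{def-stable}
Let $F$ be a matrix with $\det F=1$ and $|F\lambda|>2r$ for all $\lambda\in\Lambda\setminus\{0\}$. We say that $F$ is stable if there is $c>0$ such that, on the torus $\R^2/F\Lambda$ and at the configuration $h_X=FX$,
$$\mathrm D^2\mathcal V(h)[e,e]\geq c\|De\|^2\qquad\text{for all }\eps\text{ and all }e:\Lambda_\eps\to\R^2 .$$
\end{Definition}

This is the usual phonon stability condition for the crystal $F\Lambda$. For $r>0$ the energy per cell of this crystal is
$$W(F):=\frac12\int_{(\R^2/F\Lambda)\setminus B_r}|\nabla\psi_F|^2\dd y,\qquad\text{where }-\Delta\psi_F=1\text{ outside }B_r,\quad\psi_F=0\text{ on }\partial B_r .$$
For $r=0$ we set $W(F):=\frac12\lim_{y\to0}\big(G_F(y)+\frac1{2\pi}\log|y|\big)$, where $G_F$ is the Green function of $\R^2/F\Lambda$.
Let $\mu:=m-\pi r^2$, so that $1+\mu$ is the mean density of the mixture. The limit system is incompressible elastodynamics with stored energy $W$:
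\begin{equation}\label{ELAS}
(1+\mu)\,\partial_t^2Y-\div\big(\mathrm DW(\nabla Y)\big)+(\nabla p)\circ Y=0,\qquad\det\nabla Y=1 .
\end{equation}
The unknowns $Y(t,X)-X$ and $p(t,x)$ are periodic. The function $W$ is extended smoothly off $\{\det F=1\}$, and the choice of the extension only affects $p$. We denote by $u:=\partial_tY\circ Y^{-1}$ the Eulerian velocity.

Our main result is the following derivation of \eqref{ELAS} from the laws of Euler and Newton.

\begin{theorem}\label{THEO}
Let $(Y,p)$ be a $C^\infty$ solution of \eqref{ELAS} on $[0,T]$ such that $\int_\T u=0$ and $\nabla Y(t,X)$ is stable for all $(t,X)$. There exist a smooth vector field $v_1$ on $\T$ and constants $c_*,C,\eps_0>0$ with the following property. Let $\eps\leq\eps_0$ and assume that
\begin{multline}\label{data}
\sum_{X\in\Lambda_\eps}\Big(\eps^{-2}\big|h_X(0)-Y(0,X)-\eps\,\partial_tY(0,X)^\perp\big|^2\\
+\big|h_X'(0)-\partial_tY(0,X)-\eps v_1(X)\big|^2\Big)\leq\frac{c_*}{|\log\eps|},
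\end{multline}
the second term being omitted if $m=0$. Then the solution of \eqref{SYS}--\eqref{circ}, or of \eqref{PV} if $r=0$, has no collision on $[0,T]$, and for all $t\in[0,T]$,
\begin{equation}\label{conv}
\max_X|h_X(t)-Y(t,X)|+\|h'(t)-\partial_tY(t,\cdot)\|+\|u^\eps(t)-u(t)\|_{H^{-1}(\T)}\leq C\eps .
\end{equation}
If $r>0$, then moreover
\begin{equation}\label{conv-en}
\Big|\frac12\int_{\mathcal F(t)}|u^\eps|^2\dd x-\frac{1-\pi r^2}2\int_\T|u|^2\dd x-\int_\T W(\nabla Y)\dd X\Big|\leq C\eps .
\end{equation}
\end{theorem}

Apart from stability, nothing is assumed on the size of the volume fraction, of the deformation or of $T$. The next result shows that stability does hold at positive volume fraction.

\begin{theorem}\label{THEO-tri}
Let $\Lambda$ be the triangular lattice. There is $r_0>0$ such that, for each $r\in[0,r_0]$, every matrix of determinant $1$ in a neighborhood of $SO(2)$ is stable.
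\end{theorem}

Thus a mixture of a perfect fluid and of rigid bodies, whose energy is purely kinetic, resists shear. By \eqref{conv-en}, its elastic energy is the part of the kinetic energy which is lost in the weak limit.
For an example, let $k\neq0$ belong to the dual lattice $\Lambda^*:=\{k:k\cdot\Lambda\subset2\pi\mathbb Z\}$. The map $Y=X+s(t,k\cdot X)k^\perp$ solves \eqref{ELAS} if
$$(1+\mu)|k|^2\partial_t^2s=\partial_x\big(W_*'(\partial_xs)\big),\qquad W_*(\sigma):=W(\mathrm{Id}+\sigma k^\perp\otimes k).$$
In the setting of Theorem~\ref{THEO-tri} this wave equation is strictly hyperbolic for small $\partial_xs$, by \eqref{LH} below. The limit is then a propagating shear wave, whereas shear flows of the Euler equations are steady. For $r=0$ the speed of small waves is $(16\pi(1+m))^{-1/2}$. For the general Cauchy theory of systems like \eqref{ELAS}, which we do not use, see \cite{ES,HR}.

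The sum in \eqref{data} is not normalized. Moving a single disc by one lattice spacing gives it a contribution of order one, so that, up to the logarithm, we allow all perturbations which are too small to create a defect. Disordered configurations, walls and non-circular bodies are not covered, and we do not estimate $r_0$.

For a fixed number of bodies, Glass, Lacave, Munnier and Sueur \cite{GLMS} recast Newton's laws as an ODE made of a geodesic part, a gyroscopic force, a force due to the circulations and a coupling with the vorticity. Theorem~\ref{THEO} identifies the limit $N\to\infty$ of the periodic version of their equation, in a regime where none of the interactions between neighboring bodies is small.
The zero-radius limit leads to point vortices, see \cite{GLS,GLS2,GMS} for one body and \cite{GS} for a fixed number of bodies. Mean-field limits of point vortices lead in turn to the Euler equations \cite{GHL,Se} or to spray models \cite{MS,Me}. At positive volume fraction, the Euler equations have been homogenized around fixed obstacles in \cite{HLW,DG}. We know of no earlier derivation of a macroscopic dynamics for freely moving bodies in a perfect fluid at positive volume fraction.

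The idea that a perfect fluid filled with fine vortices transmits transverse waves goes back to Kelvin \cite{Ke}. Formal expansions for such convected microstructures are given in \cite{MPP}. Tkachenko \cite{Tk} solved the linearized equations for a lattice of point vortices, and found the stability of the triangular lattice and the waves which bear his name. Continuum theories of these waves are developed in the physics literature, see \cite{BC,HM,So}; to our knowledge they had not been justified at the nonlinear level. For Coulomb particles in a neutralizing background, the limits proved in \cite{HKI,RS} give fluid equations under the condition that the energy of the microscopic arrangement is negligible, and \cite{RS} asks what happens otherwise. System \eqref{PV} is at the corresponding threshold for vortices.

For short-range potentials, the passage from atoms to elastodynamics is due to E and Ming \cite{EM} and to Ortner and Theil \cite{OT}. We follow their scheme, which combines consistency with phonon stability. Here, however, the interaction has long range and involves all the bodies at once, and the equations contain terms of size $1/\eps$. From these terms arise both the incompressibility constraint and the inertia of the fluid. We treat the vortex sheets on the discs as additional unknowns, which leaves only pair interactions, and we split these as in Ewald summation. The long-range part is then handled by a modulated energy in the spirit of \cite{Se,HKI}. We modulate around a moving lattice rather than around a smooth density, and this gives a commutator estimate with no additive error.

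\medskip
The paper is organized as follows. In Section~\ref{sec-ode} we reformulate the dynamics. In Section~\ref{sec-split} we decompose the energy and state the existence of an approximate solution. Theorem~\ref{THEO} is proved in Section~\ref{sec-main}. The approximate solution is constructed in Section~\ref{sec-app}, and Section~\ref{sec-tri} contains the proof of Theorem~\ref{THEO-tri}.

\section{Reformulation of the dynamics in terms of vortex sheets}\label{sec-ode}
Let $g:=-\frac1{2\pi}\log|\cdot|$. For $r>0$, let $\nu$ be the uniform probability measure on $\partial B_r$, and let $\mathcal H$ be the space of the elements of $H^{-1/2}(\partial B_r)$ with zero mass, with the Hilbert norm $|b|^2:=\langle b,g*b\rangle$. For $r=0$, let $\nu:=\delta_0$ and $\mathcal H:=\{0\}$. These distributions act on the variable $y$. Since $r<1$, they belong to $\mathcal D:=C^1(\overline{B_1})^*$. A function of $y$ defines a linear form on $\mathcal H$, hence an element of $\mathcal H$. The impulse of $b\in\mathcal H$ is
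$$\Pi b:=-\langle b,y^\perp\rangle\in\R^2,\qquad\text{so that }\Pi^*v\text{ is given by the function }y\mapsto v^\perp\cdot y .$$

A configuration is a pair $Z=(h,a)$, where $h$ describes disjoint discs and $a:\Lambda_\eps\to\mathcal H$. We associate with it a distribution $\varrho(Z)$ of mass $1$ on $\T$ and an energy:
\begin{equation}\label{def-E}
\langle\varrho(Z),f\rangle:=\Av\langle\nu+a,f(h+\eps y)\rangle,\qquad E(Z):=\frac1{2\eps^2}\langle\varrho(Z),G\varrho(Z)\rangle .
\end{equation}
Here $G$ acts by convolution. If $r=0$ the diagonal terms are omitted, so that $E=\mathcal V$. The function $E$ is smooth, and quadratic in $a$. Gradients are taken for the scalar product $(\cdot,\cdot)$ associated with $\|\cdot\|$.

\begin{prop}\label{prop-ode}
Up to the first collision, \eqref{SYS}--\eqref{circ} for $r>0$, and \eqref{PV} for $r=0$, are equivalent to
\begin{equation}\label{ODE}
\mu h''+\Pi a'-\frac1\eps h'^\perp+\nabla_hE(h,a)=0,\qquad\nabla_aE(h,a)=\Pi^*h' .
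\end{equation}
Moreover, if $\beta:\Lambda_\eps\to\mathcal H$ solves $\nabla_a^2E(h)\beta=\Pi^*v$, then
\begin{equation}\label{added}
\mathrm D_a^2E(h)[\beta,\beta]=(v,\Pi\beta)\geq\pi r^2\|v\|^2 .
\end{equation}
\end{prop}

\begin{proof}
The case $r=0$ is immediate. For $r>0$, let $U:=u^\eps$ in $\mathcal F$ and $U:=h_X'-(x-h_X)^\perp/(2\eps)$ in $\mathcal S_X$. This field is divergence-free with zero mean. By \eqref{circ}, its curl is $-1/\eps$ plus a sheet of mass $\eps$ on each circle. This defines $a$ such that
\begin{equation}\label{U}
\curl U=\frac{\varrho(Z)-1}\eps,\qquad U=-\nabla^\perp\phi,\qquad\phi:=\frac1\eps G\varrho(Z),\qquad E(Z)=\frac12\int_\T|U|^2 .
\end{equation}
The gradient $\nabla_aE$ is given by the function $\eps^{-1}\phi(h+\eps y)$. Condition \eqref{BC} says that this function differs from $h'^\perp\cdot y$ by a constant on $\partial B_r$. This is the second equation in \eqref{ODE}.

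Inside $\mathcal S_X$ the field $U$ solves the Euler equations with the pressure $p_{\rm in}:=-h_X''\cdot(x-h_X)+|x-h_X|^2/(8\eps^2)$, and $-\int_{\partial\mathcal S_X}p_{\rm in}n=\eps^2\pi r^2h_X''$. Hence \eqref{Newton} reads
$$\eps^2\mu h_X''=-\int_{\partial\mathcal S_X}(p^\eps-p_{\rm in})n\dd s .$$
Let $\sigma$ be the density of the sheet, and let $\bar U$ be the half-sum of the two traces of $U$, so that $\bar U-h_X'=w\tau$ for a scalar $w$. We subtract the tangential components of the Euler equations on the two sides of the circle. In the frame of the disc this gives $\partial_t\sigma+\partial_s(\sigma w+p^\eps-p_{\rm in})=0$. Since $\eps^2\Pi a_X=-\int\sigma(x-h_X)^\perp\dd s$ and $\tau^\perp=-n$, an integration by parts yields
$$\eps^2(\mu h_X''+\Pi a_X')=\int_{\partial\mathcal S_X}\sigma wn\dd s=\eps h_X'^\perp-\int_{\partial\mathcal S_X}\sigma\bar U^\perp\dd s .$$
The action of the sheet on itself does not contribute to the last integral, because $\nabla G$ is odd. This integral is therefore $\partial E/\partial h_X=\eps^2(\nabla_hE)_X$, and we obtain the first equation in \eqref{ODE}.

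Conversely, given a solution of \eqref{ODE}, define $u^\eps$ in $\mathcal F$ by \eqref{U}. Its vorticity and its circulations are constant. Thus $\partial_tu^\eps+u^\eps\cdot\nabla u^\eps$ is curl-free and has no circulation around the discs. This defines $p^\eps$, and the same computation gives \eqref{Newton}.

Finally, the left hand side of \eqref{added} is the squared $L^2$ norm of the velocity field generated by the sheets $\beta$. Its stream function is harmonic in $\mathcal S_X$ and affine on $\partial\mathcal S_X$, so that this field equals $v_X$ in $\mathcal S_X$.
\end{proof}

The second equation in \eqref{ODE} determines $a$ as an affine function of $h'$. By \eqref{added}, the first one is then a second-order ODE whose inertia matrix is at least $m$, as in \cite{GLMS}; if $m=0$ it is of first order. Its solution continues as long as the discs stay apart and $h'$ stays bounded. We also note that
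\begin{equation}\label{V-E}
\mathcal V(h)=\min_aE(h,a)-\frac{\pi r^4}{16},\qquad\text{and, for }r>0,\quad E=\frac12\int_{\mathcal F}|u^\eps|^2+\frac{\pi r^2}2\|h'\|^2+\frac{\pi r^4}{16}.
\end{equation}

\section{Decomposition of the energy into short and long range parts}\label{sec-split}
Let $\mathcal K$ be a compact set of matrices $F$ with $\det F=1$ and $|F\lambda|>2r$ for $\lambda\in\Lambda\setminus\{0\}$. In the proof of Theorem~\ref{THEO} it is the range of $\nabla Y$. We fix $L>0$ such that
\begin{equation}\label{alias}
|F^{-t}k|\geq4L\quad\text{for all }k\in\Lambda^*\setminus\{0\}\text{ and all }F\text{ near }\mathcal K,
\end{equation}
and a radial function $\chi\in C_c^\infty(B_L;[0,1])$ equal to $1$ near $0$. We write $\chi(\eps\partial)$ for the Fourier multiplier with symbol $\chi(\eps\xi)$, and similarly for other symbols. Constants never depend on $\eps$.

For a variation $z=(e,b)$ of a configuration we use the quantities
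$$[z]^2:=\|De\|^2+\|b\|^2,\qquad[z]_\infty:=\|De\|_\infty+\|b\|_\infty,\qquad\|e\|_1^2:=\|e\|^2+\|De\|^2 .$$
We recall the elementary inequalities
\begin{equation}\label{sob}
\|D_\lambda f\|\leq C|\lambda|\|Df\|,\qquad\|f\|_\infty+\|f\|_1\leq C\eps^{-1}\|f\|,\qquad\|f\|_\infty\leq C|\log\eps|^{1/2}\|f\|_1 .
\end{equation}
The first one also holds in the maximum norm. The last one is the Cauchy--Schwarz inequality for the discrete Fourier series.

\subsection{Screened energies}
For $\kappa\in(0,\infty]$ we define $g_\kappa$ on $\R^2$ by
$$\hat g_\kappa(\xi):=\frac{1-\chi(\xi)}{|\xi|^2}+M_\kappa(\xi),\qquad M_\kappa(\xi):=\frac{\chi(\xi)}{|\xi|^2+\kappa^2},\qquad M_\infty:=0 .$$
The function $g_\kappa-g$ is smooth, and $g_\kappa$ decays rapidly at infinity with all its derivatives. We set
\begin{gather*}
w_\kappa(x,a,\tilde a):=\big\langle(\nu+a)(y)\otimes(\nu+\tilde a)(\tilde y),\,g_\kappa(x+\tilde y-y)\big\rangle,\\
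E_\kappa(Z):=\frac12\Av\sum_{\lambda\in\Lambda}w_\kappa(D_\lambda h,a,a_{\cdot+\eps\lambda}),
\end{gather*}
the term $\lambda=0$ being omitted if $r=0$. Let $G_\eps:=\chi(\eps\partial)G$. With $\varrho=\varrho(Z)$ we have
\begin{equation}\label{split}
E=E_\infty+\frac1{2\eps^2}\langle\varrho,G_\eps\varrho\rangle,\qquad E_\kappa=E_\infty+\frac12\langle\varrho,M_\kappa(\eps\partial)\varrho\rangle,
\end{equation}
up to additive constants if $r=0$. On distributions of zero mass, $M_\kappa(\eps\partial)\leq\eps^{-2}G_\eps$.

All the configurations below satisfy, for some fixed $c_0>0$,
\begin{equation}\label{sep}
|D_\lambda h|\geq2r+c_0|\lambda|\ \text{ for }\lambda\neq0,\qquad\|a\|_\infty\leq1/c_0 .
\end{equation}
In particular they are free of collisions. The derivatives of the term $\lambda\neq0$ of $E_\kappa$ then decay rapidly in $\lambda$, and the term $\lambda=0$ is a continuous quadratic function of $a$. Hence
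\begin{equation}\label{bounds}
|\mathrm DE_\kappa[z]|\leq C[z],\qquad|\mathrm D^2E_\kappa[z,\tilde z]|\leq C[z][\tilde z],\qquad|\mathrm D^3E_\kappa[z,z,\tilde z]|\leq C[z]^2[\tilde z]_\infty,
\end{equation}
with $C$ depending on $\kappa$. We also have
\begin{equation}\label{pos-a}
\mathrm D_a^2E[b,b]\geq\mathrm D_a^2E_1[b,b]\geq c\|b\|^2 .
\end{equation}
Indeed $\hat g_1\geq(1+|\xi|^2)^{-1}$, so that for every $\psi\in H^1(\T)$,
$$\mathrm D_a^2E_1[b,b]\geq2\Av\langle b,\psi(h+\eps y)\rangle-\int_\T(\eps^2|\nabla\psi|^2+\psi^2).$$
We take $\psi=\sum_X\psi_X((\cdot-h_X)/\eps)$ with $\psi_X\in H^1_0(B_{r+c_1})$, where $c_1>0$ is such that the supports are disjoint. Optimizing each $\psi_X$ gives \eqref{pos-a}, since the trace map is onto $H^{1/2}(\partial B_r)$.

\subsection{Perfect lattices}
For $F$ near $\mathcal K$ and $a\in\mathcal H$, let $W_\kappa(F,a):=\frac12\sum_\lambda w_\kappa(F\lambda,a,a)$ be the value of $E_\kappa$ at the configuration $(FX,a)$. By Poisson's formula and \eqref{alias},
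\begin{equation}\label{Wk}
W_\kappa(F,a)=W_\infty(F,a)+\frac1{2\kappa^2\det F}+\text{constant}.
\end{equation}
By \eqref{pos-a}, the quadratic function $W_\infty(F,\cdot)$ is coercive. Its minimizer $\mathsf a(F)$ is smooth in $F$. It is even in $y$ by uniqueness, so that
\begin{equation}\label{even}
\Pi\mathsf a(F)=0 .
\end{equation}
If $\det F=1$, then on $\R^2/F\Lambda$ the configuration $(FX,a)$ satisfies $\chi(\eps\partial)\varrho=1$, so that the last term in the first identity of \eqref{split} vanishes. By translation invariance, $Z_F:=(FX,\mathsf a(F))$ realizes the minimum in \eqref{V-E}. It follows that $W_\infty(F,\mathsf a(F))-W(F)$ is a constant, equal to $\pi r^4/16$ if $r>0$. We use this identity to extend $W$ to a neighborhood of $\mathcal K$.

\begin{lemma}\label{lem-screen}
The set of stable matrices is open in $\{\det F=1\}$. If all the matrices in $\mathcal K$ are stable, then there are $\kappa,c\in(0,\infty)$ such that for all $F\in\mathcal K$,
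\begin{gather}
\mathrm D^2E_\kappa(Z_F)[z,z]\geq c[z]^2\qquad\text{for all }\eps\text{ and }z,\label{screen}\\
\mathrm D^2W(F)[v\otimes k,v\otimes k]+\kappa^{-2}(F^{-1}v\cdot k)^2\geq c|v|^2|k|^2\qquad\text{for all }v,k\in\R^2.\label{LH}
\end{gather}
Conversely, \eqref{screen} implies that $F$ is stable.
\end{lemma}

\begin{proof}
Denote by $Q$ and $Q_\kappa$ the Hessians of $E$ and $E_\kappa$ at $Z_F$, extended as Hermitian forms. They are diagonalized by the modes $z_X=(\eps v,b)\exp(i\xi\cdot FX/\eps)$, where $\xi\in\eps F^{-t}\Lambda^*$ is chosen of minimal length modulo $F^{-t}\Lambda^*$. For such a mode, $[z]^2$ is comparable to $|\xi|^2|v|^2+|b|^2$. Let $\sigma:=\nu+\mathsf a(F)$. By \eqref{split}, \eqref{alias} and $\chi(\eps\partial)\varrho(Z_F)=1$, we have for $\xi\neq0$
\begin{equation}\label{modes}
Q(z)=Q_\infty(z)+\frac{\chi(\xi)}{|\xi|^2}|\ell|^2,\qquad Q_\kappa(z)=Q_\infty(z)+M_\kappa(\xi)|\ell|^2,\qquad\ell:=\hat b(\xi)-i(\xi\cdot v)\hat\sigma(\xi).
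\end{equation}
For $\xi=0$ all these forms coincide. Thus $Q\geq Q_\kappa$, and $Q_\kappa$ is nonincreasing in $\kappa$. Since $\mathrm D^2\mathcal V[e,e]=\min_bQ(e,b)$, the last assertion of the lemma follows.

Let $F$ be stable. Then $Q(z)\geq c\|De\|^2$. By \eqref{bounds} and \eqref{pos-a} we also have $Q(z)\geq Q_1(z)\geq c\|b\|^2-C\|De\|^2$. Hence $Q(z)\geq c[z]^2$.
Consider a mode with $0<|\xi|\leq\delta$, where $\delta$ is so small that $\chi(\xi)=1$ and $|\hat\sigma(\xi)|\geq1/2$. Adding a multiple of $\xi$ to $v$, we get a mode $z_0$ for which $\ell$ vanishes, with $[z-z_0]\leq C|\ell|$. Then $Q_\infty(z_0)=Q(z_0)\geq c[z_0]^2$. By \eqref{bounds},
$$Q_\infty(z)\geq\frac c2[z]^2-C|\ell|^2,$$
with $C$ independent of $\delta$. We fix $\delta$ such that $2C\delta^2\leq1$. Then $Q_\kappa(z)\geq\frac c2[z]^2$ on these modes for all $\kappa\leq\delta$. On the modes with $|\xi|\geq\delta$ we have $Q(z)-Q_\kappa(z)\leq C\kappa^2\delta^{-4}[z]^2$. This proves \eqref{screen} at $F$ for small $\kappa$.
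For fixed $\kappa$, \eqref{screen} persists near $F$ by the continuity of the coefficients of $Q_\kappa$ and their decay in $\lambda$. This gives the openness and, by compactness and monotonicity, a single $\kappa$ for $\mathcal K$.

Finally we apply \eqref{screen} to $z_X=(v\sin(k\cdot X),b\cos(k\cdot X))$ with $k\in\Lambda^*$, and let $\eps\to0$. We find that the Hessian of $W_\kappa$ at $(F,\mathsf a(F))$ is at least $c|v|^2|k|^2$ in the direction $(v\otimes k,b)$. We minimize in $b$, and use \eqref{Wk} and $\det(F+sv\otimes k)=1+sF^{-1}v\cdot k$. This gives \eqref{LH} for $k\in\Lambda^*$, hence for all $k$ by homogeneity and density.
\end{proof}

\subsection{Slowly varying lattices}
Condition \eqref{alias} ensures that the low frequencies of a smoothly deformed lattice are those of a continuum. We fix a radial Schwartz function $\Phi$ such that $\hat\Phi=1$ on $B_{2L}$ and $\hat\Phi=0$ outside $B_{3L}$.

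\begin{lemma}\label{lem-quad}
Let $Y^\eps$ be diffeomorphisms of $\T$ with gradients near $\mathcal K$, and let $c^\eps:\T\to\mathcal D$, both being smooth in $(\eps,t,X)\in[0,\eps_0]\times[0,T]\times\T$. Define
$$\langle\varrho_d,f\rangle:=\Av\langle c^\eps,f(Y^\eps+\eps y)\rangle,\qquad\langle\varrho_c,f\rangle:=\int_\T\langle c^\eps,f(Y^\eps+\eps y)\rangle\dd X .$$
Then $\varrho_c$ is a smooth function of $(\eps,t,x)$, and $\hat\Phi(\eps\partial)\varrho_d-\varrho_c=O(\eps^\infty)$ in $C^\infty([0,T]\times\T)$.
\end{lemma}

\begin{proof}
For $\xi,k\in\Lambda^*$ let
$$I(\xi,k):=\int_\T\widehat{c^\eps(t,X)}(\eps\xi)\,\exp\big(ik\cdot X/\eps-i\xi\cdot Y^\eps(t,X)\big)\dd X .$$
The Fourier coefficients of $\varrho_c$ and $\varrho_d$ are $I(\xi,0)$ and $\sum_kI(\xi,k)$. For $k=0$ the gradient of the phase has size at least $c|\xi|$. Integrations by parts show that $I(\xi,0)$ and its derivatives in $(\eps,t)$ decay rapidly in $\xi$. For $k\neq0$ and $|\eps\xi|\leq3L$, this gradient has size at least $c|k|/\eps$ by \eqref{alias}, and the higher derivatives of the phase are $O(1/\eps)$. Hence $I(\xi,k)$ and its time derivatives are $O((\eps/|k|)^\infty)$.
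\end{proof}

The following result is proved in Section~\ref{sec-app}.

\begin{prop}\label{prop-app}
Under the assumptions of Theorem~\ref{THEO}, there are $Y^\eps=Y+O(\eps)$ and $\alpha^\eps=\mathsf a(\nabla Y)+O(\eps)$, polynomial in $\eps$ with coefficients smooth on $[0,T]\times\T$, such that $Y^\eps(0)=Y(0)+\eps\,\partial_tY(0)^\perp$ and the following holds. Let $\bar Z=(\bar h,\bar a)$ be the restriction of $(Y^\eps,\alpha^\eps)$ to $\Lambda_\eps$, and let
$$\bar\phi:=\eps^{-1}G_\eps\varrho(\bar Z),\qquad\bar u:=-\nabla^\perp\bar\phi .$$
Then, in $C^\infty([0,T]\times\T)$,
\begin{equation}\label{app1}
\hat\Phi(\eps\partial)\varrho(\bar Z)=1+\eps\curl u+O(\eps^2),\qquad\bar u=u+O(\eps),\qquad\bar s:=\frac{\partial_tY^\eps-\bar u(Y^\eps)}\eps=O(1).
\end{equation}
Moreover the residual $R=(R_h,R_a)$ defined by
$$R_h:=\mu\bar h''+\Pi\bar a'-\eps^{-1}\bar h'^\perp+\nabla_hE(\bar Z),\qquad R_a:=\nabla_aE(\bar Z)-\Pi^*\bar h'$$
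satisfies $\|R\|+\|R'\|\leq C\eps^2$ on $[0,T]$.
\end{prop}

The maps $Y^\eps$ are uniformly bi-Lipschitz, and $D_\lambda Y^\eps\to\nabla Y\lambda$ uniformly for each $\lambda$. Therefore $\bar Z$ satisfies \eqref{sep} for small $\eps$, and so does $\bar Z+z$ when $[z]_\infty$ is small.

\section{Proof of the main result}\label{sec-main}
In this section we prove Theorem~\ref{THEO}. For a configuration $Z=\bar Z+z$, with $z=(e,b)$, we set
$$\tilde\varrho:=\varrho(Z)-\varrho(\bar Z),\qquad\theta:=\eps^{-1}G_\eps\tilde\varrho,\qquad d(Z)^2:=\eps^{-1}\langle\tilde\varrho,\theta\rangle\geq\|\nabla\theta\|_{L^2}^2 .$$
The number $d=d(Z)$ measures the error on the large-scale velocity of the fluid. We introduce the local potential
$$P(t,Z):=E_\infty(Z)+P_1(t,Z),\qquad P_1(t,Z):=\Av\Big\langle\nu+a,\frac{\bar\phi(h+\eps y)-\bar\phi(h)}\eps\Big\rangle .$$
By \eqref{app1}, $P_1$ is the average of a function of $(t,h_X,a_X)$ which is affine in $a_X$ and whose derivatives are bounded uniformly in $\eps$. For a functional $A$ we write $A(Z|\bar Z):=A(Z)-A(\bar Z)-\mathrm DA(\bar Z)[z]$. The modulated energy is
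$$\mathcal E(Z):=\tfrac12d(Z)^2+P(Z|\bar Z).$$

\begin{lemma}\label{lem-coer}
There is $\delta_0>0$ such that, for small $\eps$ and $[z]_\infty\leq\delta_0$,
$$\mathcal E(Z)\geq c\big(d^2+[z]^2\big)-C\|e\|^2 .$$
\end{lemma}

\begin{proof}
Let $\kappa$ be given by Lemma~\ref{lem-screen}, and let $P_2(Z):=\langle\varrho(Z),M_\kappa(\eps\partial)\varrho(\bar Z)\rangle$. By \eqref{split},
$$E_\kappa(Z|\bar Z)=E_\infty(Z|\bar Z)+\tfrac12\langle\tilde\varrho,M_\kappa(\eps\partial)\tilde\varrho\rangle+P_2(Z|\bar Z)\leq\mathcal E(Z)+(P_2-P_1)(Z|\bar Z).$$
The function $M_\kappa(\eps\partial)\varrho(\bar Z)$ is bounded in $C^\infty$ by \eqref{app1}, so that the last term is $O(\|e\|^2+\|e\|\|b\|)$. By \eqref{bounds}, $E_\kappa(Z|\bar Z)=\frac12\bar Q(z)+O(\delta_0[z]^2)$, where $\bar Q$ is the Hessian of $E_\kappa$ at $\bar Z$.

We now freeze the coefficients. Let $\sum_i\vartheta_i^2=1$ be a smooth partition of unity on $\T$ with supports of diameter at most $\delta$. Since $|\vartheta_i(X+\eps\lambda)-\vartheta_i(X)|\leq C_\delta\eps|\lambda|$, we have
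$$\Big|\bar Q(z)-\sum_i\bar Q(\vartheta_iz)\Big|+\Big|[z]^2-\sum_i[\vartheta_iz]^2\Big|\leq C_\delta\big(\|e\|^2+\|e\|[z]+\eps[z]^2\big).$$
Let $F_i$ be a value of $\nabla Y(t,\cdot)$ on the support of $\vartheta_i$. For each $\lambda$, the coefficients of $\bar Q$ which act on $\vartheta_iz$ approach those of $\mathrm D^2E_\kappa(Z_{F_i})$ as $\delta,\eps\to0$, and both decay rapidly in $\lambda$. Thus \eqref{screen} gives $\bar Q(\vartheta_iz)\geq\frac c2[\vartheta_iz]^2$ for small $\delta$ and $\eps$. Fixing $\delta$ and then $\delta_0$, we obtain $\mathcal E\geq c[z]^2-C\|e\|^2$. We conclude by combining this with the bound $\mathcal E\geq\frac12d^2-C([z]^2+\|e\|^2)$, which follows from \eqref{bounds}.
\end{proof}

The next lemma replaces integration by parts for sums over the lattice.

\begin{lemma}\label{lem-samp}
Let $\Theta$ be a trigonometric polynomial on $\T$ with frequencies $|\xi|\leq2L/\eps$, let $c:\Lambda_\eps\to\mathcal D$, and let $h=\bar h+e$ with $\|e\|_\infty\leq C_0\eps$. Then, with $C$ depending on $C_0$,
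\begin{align}
|\Av\langle c,\Theta(h+\eps y)\rangle|&\leq C\|c\|\,\|\Theta\|_{L^2},\label{samp1}\\
|\Av\langle c,\Theta(h+\eps y)-\Theta(\bar h+\eps y)\rangle|&\leq C\big(\|c\|_\infty+\|Dc\|_\infty\big)\|e\|_1\|\Theta\|_{L^2}.\label{samp2}
\end{align}
\end{lemma}

\begin{proof}
Since $\Theta=\hat\Phi(\eps\partial)\Theta$, we have
$$\Av\langle c,\Theta(h+\eps y)\rangle=\int_\T\Theta\,I_hc,\qquad I_hc(x):=\sum_{X\in\eps\Lambda}\Big\langle c_X,\Phi\Big(\frac{x-h_X}\eps-y\Big)\Big\rangle .$$
Let $X_0=X_0(x)$ be a point of $\eps\Lambda$ nearest to $(Y^\eps)^{-1}(x)$. Each value of $X_0$ is taken on a set of area $O(\eps^2)$. The decay of $\Phi$ gives $|I_hc(x)|\leq C\sum_\lambda(1+|\lambda|)^{-5}|c_{X_0+\eps\lambda}|$, and \eqref{samp1} follows.

By Lemma~\ref{lem-quad}, the function $\bar n:=\sum_X\Phi((\cdot-\bar h_X)/\eps)$ is bounded in $C^2$. Moreover
$$\nabla I_{\bar h}c(x)=\sum_{\lambda\in\Lambda}\Big\langle(D_\lambda c)_{X_0},\nabla\Phi\Big(\frac{x-\bar h_{X_0+\eps\lambda}}\eps-y\Big)\Big\rangle+\langle c_{X_0},\nabla\bar n(x-\eps y)\rangle .$$
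Hence $\|\nabla I_{\bar h}c\|_{L^2}\leq C\|c\|_1$, and therefore
\begin{equation}\label{samp3}
|\Av\langle c,\nabla\Theta(\bar h+\eps y)\rangle|\leq C\|c\|_1\|\Theta\|_{L^2}.
\end{equation}
By Taylor's series, the quantity to be estimated in \eqref{samp2} is the sum over the multi-indices $\gamma\neq0$ of $\frac1{\gamma!}\Av\langle c\,e^\gamma,\partial^\gamma\Theta(\bar h+\eps y)\rangle$. We apply \eqref{samp3} to a derivative of $\Theta$ of order $|\gamma|-1$, whose norm is at most $(2L/\eps)^{|\gamma|-1}\|\Theta\|_{L^2}$. Since
$$\|c\,e^\gamma\|_1\leq C|\gamma|\big(\|c\|_\infty+\|Dc\|_\infty\big)(C_0\eps)^{|\gamma|-1}\|e\|_1,$$
the series converges and gives \eqref{samp2}.
\end{proof}

From now on $Z(t)$ is the solution of \eqref{ODE}, and
$$\mathcal N^2:=\|e\|^2+\|e'\|^2+[z]^2+d^2 .$$
We work on a time interval on which
\begin{equation}\label{boot}
\mathcal N\leq\eps|\log\eps|^{-1/2}.
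\end{equation}
By \eqref{sob}, we then have $[z]_\infty\leq C|\log\eps|^{-1/2}$ and $\|e\|_\infty\leq C\eps$. Thus \eqref{sep} holds on the segment between $\bar Z$ and $Z$, and the two lemmas above apply. Let
$$j:=\bar u(h)-\bar u(\bar h),\qquad\text{so that}\qquad\|j\|\leq C\|e\|,\quad\|j\|_1\leq C\|e\|_1,\quad\|j'\|\leq C(\|e\|+\|e'\|).$$
We subtract the equations for $Z$ and $\bar Z$. Since $\eps^{-1}G_\eps\varrho(Z)=\bar\phi+\theta$ and $\nabla\bar\phi=\bar u^\perp$, we get
\begin{align}
\mu e''+\Pi b'-\frac1\eps(e'-j)^\perp+\frac1\eps\langle\nu+a,\nabla\theta(h+\eps y)\rangle+\nabla_hP(Z)-\nabla_hP(\bar Z)&=-R_h,\label{eq-e}\\
-\Pi^*e'+\frac1\eps\theta(h+\eps y)+\nabla_aP(Z)-\nabla_aP(\bar Z)&=-R_a.\label{eq-b}
\end{align}
We will multiply these equations by $e'-j$ and $b'$, which cancels the gyroscopic term. The remaining singular terms are the object of the following commutator estimate.

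\begin{lemma}\label{lem-comm}
Under \eqref{boot},
$$\mathcal W:=\frac1\eps\Av\Big(\langle\nu+a,(e'-j)\cdot\nabla\theta(h+\eps y)\rangle+\langle b',\theta(h+\eps y)\rangle\Big)=\frac{\rm d}{{\rm d}t}\frac{d^2}2+O(\mathcal N^2).$$
\end{lemma}

\begin{proof}
We have $\frac12(d^2)'=\eps^{-1}\langle\partial_t\tilde\varrho,\theta\rangle$ and
$$\langle\partial_t\varrho(Z),\theta\rangle=\Av\big(\langle\nu+a,h'\cdot\nabla\theta(h+\eps y)\rangle+\langle a',\theta(h+\eps y)\rangle\big).$$
We insert $h'=(e'-j)+\bar u(h)+\eps\bar s$ and $a'=b'+\bar a'$. As $\bar a'$ has zero mass, we obtain
$$\eps^{-1}\langle\partial_t\varrho(Z),\theta\rangle=\mathcal W+\eps^{-1}\langle\varrho(Z),\bar u\cdot\nabla\theta\rangle+\Av\langle c(Z),\nabla\theta(h+\eps y)\rangle,$$
where $c(Z):\Lambda_\eps\to\mathcal D^2$ acts on vector fields $f(y)$ by
$$\langle c(Z),f\rangle:=\Big\langle\nu+a,\Big(\bar s+\frac{\bar u(h)-\bar u(h+\eps y)}\eps\Big)\cdot f(y)\Big\rangle+\int_0^1\langle\bar a',y\cdot f(sy)\rangle\dd s .$$
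The same identity holds for $\bar Z$, without $\mathcal W$. By \eqref{app1}, $c(\bar Z)$ and $Dc(\bar Z)$ are uniformly bounded, and $\|c(Z)-c(\bar Z)\|\leq C(\|e\|+\|b\|)$. Lemma~\ref{lem-samp}, applied to the components of $\nabla\theta$, then gives
$$\tfrac12(d^2)'=\mathcal W+\eps^{-1}\langle\tilde\varrho,\bar u\cdot\nabla\theta\rangle+O\big((\|e\|_1+\|b\|)d\big).$$

Both $\bar u$ and $\theta$ have frequencies at most $L/\eps$. Let $\zeta$ be the projection of $\tilde\varrho/\eps$ on the frequencies $|\xi|\leq2L/\eps$. Since $\div\bar u=0$,
$$\eps^{-1}\langle\tilde\varrho,\bar u\cdot\nabla\theta\rangle=\langle\zeta,\bar u\cdot\nabla G_\eps\zeta\rangle=\tfrac12\langle\zeta,(\bar u\cdot\nabla G_\eps-G_\eps\,\bar u\cdot\nabla)\zeta\rangle .$$
The symbol of $G_\eps$ is radial and its gradient is $O(|\xi|^{-3})$, uniformly in $\eps$. Also $\hat{\bar u}(\xi-\xi')\cdot\xi'=\hat{\bar u}(\xi-\xi')\cdot\xi$. For $\xi,\xi'\neq0$, the Fourier kernel of the commutator is therefore bounded by
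$$C\frac{|\xi-\xi'|\,|\hat{\bar u}(\xi-\xi')|}{\min(|\xi|,|\xi'|)^2}\leq C\frac{(1+|\xi-\xi'|)^2|\hat{\bar u}(\xi-\xi')|}{|\xi|\,|\xi'|}.$$
By Young's inequality the commutator term is $O(\|\zeta\|_{H^{-1}}^2)$. Since $\chi=1$ near $0$, we have $\|\zeta\|_{H^{-1}}\leq C(d+\eps\|\zeta\|_{L^2})$. Finally
$$\langle\tilde\varrho,\Theta\rangle=\Av\langle b,\Theta(h+\eps y)\rangle+\Av\langle\nu+\bar a,\Theta(h+\eps y)-\Theta(\bar h+\eps y)\rangle,$$
so that $\eps\|\zeta\|_{L^2}\leq C(\|b\|+\|e\|_1)$ by Lemma~\ref{lem-samp} and duality.
\end{proof}

The number $\mu$ may vanish or be negative. Nevertheless the energy controls the velocities.

\begin{lemma}\label{lem-kin}
Under \eqref{boot}, $\ \frac\mu2\|e'\|^2+\mathcal E(Z)\geq c\mathcal N^2-C\|e\|^2-C\eps^4$.
\end{lemma}

\begin{proof}
If $r=0$ and $m>0$, this is Lemma~\ref{lem-coer}. If $r=m=0$, we multiply \eqref{eq-e} by $\eps$ and use \eqref{samp1}, \eqref{bounds} and \eqref{sob}. This gives
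\begin{equation}\label{massless}
\|e'\|\leq C(d+\|e\|_1+\eps^3),
\end{equation}
and Lemma~\ref{lem-coer} is again sufficient.

Let $r>0$. Let $\beta$ solve $\nabla_a^2E(h)\beta=\Pi^*e'$ and set $q:=(e',\Pi\beta)$. By \eqref{pos-a} and \eqref{added},
$$\|\beta\|\leq C\|e'\|,\qquad q\geq c\|\beta\|^2,\qquad q\geq\pi r^2\|e'\|^2 .$$
The function $\mathcal E(h,\cdot)$ is quadratic with Hessian $\nabla_a^2E(h)$. By \eqref{eq-b}, its gradient at $a$ is $\Pi^*e'-R_a$. Hence
$$\mathcal E(h,a)=\mathcal E(h,a-\beta)+\tfrac12q-(R_a,\beta).$$
Since $\mu>-\pi r^2$, we have $\mu\|e'\|^2+q\geq c(\|e'\|^2+q)$. Lemma~\ref{lem-coer} applies to $(h,a-\beta)$, because $\|\beta\|_\infty\leq C\eps^{-1}\mathcal N$ is small. It remains to observe that $d(h,a)\leq d(h,a-\beta)+q^{1/2}$, since $G_\eps\leq G$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{THEO}]
\emph{Energy estimate.} We take the scalar products of \eqref{eq-e} with $e'-j$ and of \eqref{eq-b} with $b'$, and add the results. The terms $(\Pi b',e')$ cancel. The other inertial terms give
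$$\frac{\rm d}{{\rm d}t}\Big(\frac\mu2\|e'\|^2-(\mu e'+\Pi b,j)\Big)+(\mu e'+\Pi b,j'),$$
where the last product is $O(\mathcal N^2)$. For the potential terms, we differentiate the identity $P(Z|\bar Z)=\int_0^1(1-s)\mathrm D^2P(\bar Z+sz)[z,z]\dd s$ and find
$$\frac{\rm d}{{\rm d}t}P(Z|\bar Z)=\big(\nabla P(Z)-\nabla P(\bar Z),z'\big)+\int_0^1(1-s)\big(\partial_t\mathrm D^2P[z,z]+\mathrm D^3P[z,z,\bar Z']\big)\dd s,$$
the integrand being evaluated at $\bar Z+sz$. As $\bar h'$, $D\bar h'$ and $\bar a'$ are uniformly bounded, \eqref{bounds} shows that the integral is $O(\mathcal N^2)$. So is $(\nabla_hP(Z)-\nabla_hP(\bar Z),j)$. The right hand sides give $-(R,z)'+O(\eps^2\mathcal N)$. Let
$$H:=\frac\mu2\|e'\|^2+\mathcal E(Z)-(\mu e'+\Pi b,j)+(R,z)+C_1\big(\|e\|^2+\eps^4\big).$$
By Lemma~\ref{lem-comm}, $H'\leq C(\mathcal N^2+\eps^4)$. By Lemma~\ref{lem-kin}, $H$ is comparable to $\mathcal N^2+\eps^4$ if $C_1$ is large. Gronwall's lemma yields
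\begin{equation}\label{gron}
\mathcal N(t)\leq C\big(\mathcal N(0)+\eps^2\big)\qquad\text{as long as \eqref{boot} holds and }t\leq T .
\end{equation}

\emph{Initial data.} We take for $v_1$ the coefficient of $\eps$ in $\partial_tY^\eps(0)$. At $t=0$ let $\iota:=\eps^{-1}\|e\|+\|e'\|+\eps^2$, without the term $\|e'\|$ if $m=0$. By \eqref{data},
$$\iota\leq C\sqrt{c_*}\,\eps|\log\eps|^{-1/2}+C\eps^2,\qquad\|e\|_\infty\leq\sqrt{c_*}\,\eps|\log\eps|^{-1/2}.$$
We claim that $\mathcal N(0)\leq C\iota$. First, $\|e\|_1\leq C\iota$ by \eqref{sob}. Let $\tilde\varrho_0,\theta_0,d_0$ be associated with the configuration $(h,\bar a)$. By \eqref{samp1},
$$d_0^2=\frac1\eps\int_0^1\Av\langle\nu+\bar a,e\cdot\nabla\theta_0(\bar h+se+\eps y)\rangle\dd s\leq C\iota\,d_0 .$$
The second equation in \eqref{ODE} gives
$$-\nabla_a^2E(h)b=\nabla_aE(h,\bar a)-\Pi^*h'=\frac1\eps\theta_0(h+\eps y)+\nabla_aP(h,\bar a)-\nabla_aP(\bar Z)-\Pi^*e'+R_a .$$
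As a linear form on $\mathcal H$, the first term on the right is $\int_0^1y\cdot\nabla\theta_0(h+\eps sy)\dd s$, and its norm is $O(d_0)$ by \eqref{samp1}. Thus the whole right hand side has norm $O(\iota)$. By \eqref{pos-a}, $\|b\|^2+\mathrm D_a^2E[b,b]\leq C\iota^2$, and then $d\leq d_0+\mathrm D_a^2E[b,b]^{1/2}\leq C\iota$. If $m=0$ we also use \eqref{massless}, whose proof only requires the present bound on $\|e\|_\infty$. This proves the claim.

If $c_*$ and $\eps_0$ are small, then \eqref{gron} improves \eqref{boot} by a factor $2$. By continuity, the solution exists and satisfies \eqref{boot} and \eqref{sep} on $[0,T]$.

\emph{Conclusion.} The bounds on $h$ and $h'$ in \eqref{conv} follow from $\|e\|_\infty+\|e'\|\leq C\eps$. The function $\phi=\eps^{-1}G\varrho(Z)$ satisfies
$$\phi=\bar\phi+\theta+\eps\sum_{X\in\eps\Lambda}\big(g_\infty*(\nu+a_X)\big)\Big(\frac{\cdot-h_X}\eps\Big).$$
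The functions $g_\infty*(\nu+a_X)$ are bounded in $L^2$ and decay rapidly, so that the last term is $O(\eps)$ in $L^2(\T)$. The field $u^\eps+\nabla^\perp\phi$ is the skew gradient of a function of size $O(\eps)$ supported in the discs. Since $\bar u=u+O(\eps)$ and $\|\nabla\theta\|_{L^2}\leq\eps$, we obtain \eqref{conv}.

For $r>0$, \eqref{bounds} gives $E_\infty(Z)=E_\infty(\bar Z)+O(\eps)=\int W(\nabla Y)+\pi r^4/16+O(\eps)$. By the triangle inequality and \eqref{app1}, $\eps^{-1}\langle\varrho(Z),G_\eps\varrho(Z)\rangle^{1/2}=\|u\|_{L^2}+O(\eps+d)$. Now \eqref{conv-en} follows from \eqref{split} and \eqref{V-E}.
\end{proof}

\section{Construction of the approximate solution}\label{sec-app}
This section contains the proof of Proposition~\ref{prop-app}. We treat the large-scale stream function as a third unknown and solve the equations order by order.

\medskip\noindent{\it Residuals.}
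In this paragraph $(Y,\alpha,\varphi)$ denotes any family, smooth in $(\eps,t,X)$ up to $\eps=0$, such that $\nabla Y$ is near $\mathcal K$, $\alpha$ has values in $\mathcal H$ and $\varphi$ has zero mean. We set $u:=-\nabla^\perp\varphi$ and $D_t:=\partial_t+u\cdot\nabla$. We write $Y_\#f:=(f/\det\nabla Y)\circ Y^{-1}$ and $J:=Y_\#1$. The gradients $\nabla_hE_\infty$ and $\nabla_aE_\infty$ at the sampled configuration are the restrictions to $\Lambda_\eps$ of
$$S_h:=\frac12\sum_{\lambda\neq0}D_{-\lambda}\big(\partial_xw_\infty(D_\lambda Y,\alpha,\alpha(\cdot+\eps\lambda))\big),\qquad S_a:=\sum_\lambda\partial_aw_\infty(D_\lambda Y,\alpha,\alpha(\cdot+\eps\lambda)).$$
Since $D_\lambda f=\int_0^1\lambda\cdot\nabla f(\cdot+s\eps\lambda)\dd s$, these functions are smooth up to $\eps=0$, where they equal $-\div\partial_FW_\infty(\nabla Y,\alpha)$ and $\partial_aW_\infty(\nabla Y,\alpha)$. Let $\varrho_c$ be the function given by Lemma~\ref{lem-quad} for $c=\nu+\alpha$. Then $\varrho_c=J+\eps J_1$, where $J_1$ is smooth and has zero mean. As $\langle\alpha,y\rangle=(\Pi\alpha)^\perp$, we have $J_1=\curl Y_\#\Pi\alpha$ at $\eps=0$. We define
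\begin{align*}
\Psi&:=\mu Y''+\Pi\alpha'+S_h+\eps^{-1}\langle\nu+\alpha,\nabla\varphi(Y+\eps y)-\nabla\varphi(Y)\rangle,\\
R_1&:=Y'-u(Y)+\eps\Psi^\perp,\\
R_2&:=S_a+\eps^{-1}\big(\varphi(Y+\eps y)-\varphi(Y)\big)-\Pi^*Y',\\
R_3&:=\varrho_c-1-\eps\curl u,\\
R_4&:=D_t(\curl u-J_1)+\curl Y_\#\Psi .
\end{align*}
All these functions are smooth up to $\eps=0$, and $R_3$ and $R_4$ have zero mean. The conditions $R_1=R_2=0$ express \eqref{ODE}, and $R_3=0$ is the Biot--Savart law. From $\partial_tJ+\div Y_\#Y'=0$ we deduce the identity
\begin{equation}\label{key}
D_tR_3+\div Y_\#R_1=-\eps R_4 .
\end{equation}
At $\eps=0$ we have
\begin{equation}\label{zero}
\begin{gathered}
R_1=Y'-u(Y),\qquad R_2=\partial_aW_\infty(\nabla Y,\alpha)-\Pi^*R_1,\qquad R_3=J-1,\\
R_4=\curl\Big(D_tu+Y_\#\big(\mu Y''-\div\partial_FW_\infty(\nabla Y,\alpha)\big)\Big)+\mathcal L_{Y,\varphi}(\Pi\alpha),
\end{gathered}
\end{equation}
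where $\mathcal L_{Y,\varphi}$ is a linear operator whose values have zero mean.

\medskip\noindent{\it Induction.}
We return to the solution $(Y,p,u)$ of Theorem~\ref{THEO}, and $D_t$ now refers to its velocity. We show that for each $k\geq1$ there is a family $(Y^\eps,\alpha^\eps,\varphi^\eps)$, polynomial in $\eps$, such that
\begin{equation}\label{Hk}
Y^\eps(0)=Y(0)+\eps Y'(0)^\perp,\qquad R_1,R_2,R_4=O(\eps^k),\qquad R_3|_{t=0}=O(\eps^{k+1}).
\end{equation}
By \eqref{key}, this implies $R_3=O(\eps^k)$.

For $k=1$ we take $Y^\eps:=Y+\eps Y'(0)^\perp$, $\alpha^\eps:=\mathsf a(\nabla Y)$, and $\varphi^\eps$ such that $u=-\nabla^\perp\varphi^\eps$; this is possible since $\int u=0$. The four quantities in \eqref{zero} vanish by \eqref{even} and \eqref{ELAS}. At $t=0$ we have $J=1-\eps\div u^\perp+O(\eps^2)=1+\eps\curl u+O(\eps^2)$ and $J_1=O(\eps)$, so that $R_3=O(\eps^2)$.

Assume \eqref{Hk}, and let $q_i$ be the coefficient of $\eps^k$ in $R_i$. By \eqref{key},
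\begin{equation}\label{compat}
D_tq_3+\div(q_1\circ Y^{-1})=0,\qquad q_3(0)=0 .
\end{equation}
We add $\eps^k(Y_k,\alpha_k,\varphi_k)$ to the family, with $Y_k(0)=0$. This adds to $q_i$ the linearization of the corresponding expression in \eqref{zero}. Let $v:=Y_k\circ Y^{-1}$ and $u_k:=-\nabla^\perp\varphi_k$. We call known a smooth function which does not depend on the correction. The new coefficients of $R_1$ and $R_2$ vanish if and only if
\begin{equation}\label{uk}
u_k=D_tv-v\cdot\nabla u+q_1\circ Y^{-1},\qquad\alpha_k=\mathrm D\mathsf a(\nabla Y)\nabla Y_k+\alpha_*,
\end{equation}
where $\alpha_*:=-(\partial_a^2W_\infty)^{-1}(q_2+\Pi^*q_1)$. By \eqref{even}, $\Pi\alpha_k=\Pi\alpha_*$ is known. By \eqref{compat}, the field $u_k$ given by \eqref{uk} is divergence-free as soon as $\div v=q_3$, which we impose.

We now linearize $R_4$. Differentiating the first relation in \eqref{uk}, we see that the variation of $D_tu$ is $Y_k''\circ Y^{-1}-v\cdot\nabla D_tu$ plus a known term. If $f$ has the variation $f_k$, then that of $Y_\#f$ is $f_k\circ Y^{-1}-(v\cdot\nabla+q_3)(f\circ Y^{-1})$. By \eqref{ELAS}, the terms containing $v\cdot\nabla$ add up to $\nabla^2p\,v$. Every function with zero mean is a curl. Hence there is a known vector field $f_*$ such that the new coefficient of $R_4$ vanishes if, for some $p_k$,
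\begin{equation}\label{lin}
(1+\mu)Y_k''-\div\big(\mathrm D^2W(\nabla Y)\nabla Y_k\big)+\nabla^2p(Y)Y_k+\nabla p_k(Y)=f_*,\qquad\div v=q_3 .
\end{equation}
A function of $t$ alone may be added to $f_*$, since only its curl matters.

At $t=0$ the correction changes $R_3$ by $\eps^{k+1}\curl(Y_\#\Pi\alpha_*-u_k)+O(\eps^{k+2})$. We choose $u_k(0)$, divergence-free with zero mean, so that $R_3|_{t=0}$ becomes $O(\eps^{k+2})$. In view of \eqref{uk}, the initial data for \eqref{lin} are
$$Y_k(0)=0,\qquad Y_k'(0)=u_k(0)\circ Y(0)-q_1(0).$$
They are compatible with the constraint by \eqref{compat}.

To solve \eqref{lin}, let $F:=\nabla Y$. By Piola's identity $\div(F^{-1}Y_k)=(\div v)\circ Y$. The constraint thus says that $V:=F^{-1}Y_k-\nabla\Delta^{-1}(q_3\circ Y)$ is divergence-free. We multiply the equation by $F^t$, which turns the pressure term into $\nabla(p_k\circ Y)$, and apply the Leray projector $\mathbb P$. We obtain
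$$\mathbb P\big((1+\mu)F^tFV''+BV'+\mathcal AV\big)=\text{known},$$
where $B$ is a smooth matrix and $\mathcal A$ is a second-order operator with smooth coefficients. Its principal part is associated with the symmetric form $\int\mathrm D^2W(F)[F\nabla V,F\nabla V]$. By \eqref{LH} and G\aa rding's inequality, this form is at least $c\|V\|_{H^1}^2-C\|V\|_{L^2}^2$ on divergence-free fields. We thus have a linear wave equation with coercive energy. The Fourier--Galerkin scheme, with the usual energy estimates for $V$ and its spatial derivatives, gives a smooth solution on $[0,T]$.

It remains to ensure that $u_k$ has zero mean, so that $\varphi_k$ exists. Adding a vector $\gamma(t)$ to $Y_k$ adds $\gamma'$ to $\int u_k$. It changes the left hand side of the first equation in \eqref{lin} by $(1+\mu)\gamma''+\nabla(\gamma\cdot\nabla p)(Y)$, which is harmless. We take $\gamma'=-\int u_k$ and $\gamma(0)=0$; then $\gamma'(0)=0$ and the initial data are unchanged. This proves \eqref{Hk} at the order $k+1$.

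\medskip\noindent{\it Conclusion.}
We take $k=4$. By Lemma~\ref{lem-quad} and $R_3=O(\eps^4)$,
$$\hat\Phi(\eps\partial)\varrho(\bar Z)=1-\eps\Delta\varphi^\eps+O(\eps^4),\qquad\text{hence}\quad\bar\phi=\varphi^\eps+O(\eps^3)\quad\text{in }C^\infty([0,T]\times\T).$$
Together with $R_1=O(\eps^4)$, this gives \eqref{app1}. By \eqref{split}, $R_h$ and $R_a$ are the restrictions to $\Lambda_\eps$ of $-\eps^{-1}R_1^\perp$ and $R_2$, computed with $\bar\phi$ in place of $\varphi^\eps$. They are therefore $O(\eps^2)$, and so are their time derivatives. \qed

\section{Proof of Theorem~\ref{THEO-tri}}\label{sec-tri}
Stability is an open condition by Lemma~\ref{lem-screen}, and it is preserved when $F$ is multiplied on the left by a rotation. We may therefore take $\mathcal K=\{\mathrm{Id}\}$. The shortest nonzero vectors of $\Lambda$ and $\Lambda^*$ have lengths $s_1:=(2/\sqrt3)^{1/2}\in(1,2)$ and $2\pi s_1$.

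\medskip\noindent{\it Point vortices.}
For $r=0$ the linear stability was found by Tkachenko \cite{Tk} by means of elliptic functions. We give a different proof, which yields the uniform bound that we need. By \eqref{modes}, we must show that
\begin{equation}\label{symb}
q(\xi):=\sum_{\lambda\neq0}(1-\cos\xi\cdot\lambda)\,\partial_v^2g_\infty(\lambda)+\chi(\xi)\frac{(\xi\cdot v)^2}{|\xi|^2}\geq c|\xi|^2
\end{equation}
for all real unit vectors $v$ and all $\xi\neq0$ of minimal length modulo $\Lambda^*$.

The first ingredient is an inequality of Lebl\'e \cite{Le}. Let $\omega_\lambda:=1-\cos\xi\cdot\lambda$ and $c_\lambda:=(\lambda\cdot v)^2/|\lambda|^2$. If $S$ is the set of vertices of a regular hexagon centered at $0$, then
\begin{equation}\label{hexa}
\sum_{\lambda\in S}\omega_\lambda c_\lambda\geq\frac14\sum_{\lambda\in S}\omega_\lambda .
\end{equation}
For completeness, choose three vertices with zero sum, with weights $\omega_1,\omega_2,\omega_3$. Using $\cos^2t=\frac12(1+\cos2t)$, we see that it is enough to prove $|\sum_l\omega_l\exp(2\pi il/3)|\leq\frac12\sum_l\omega_l$. This is equivalent to $\sum_l\omega_l^2\leq2\sum_{l<l'}\omega_l\omega_{l'}$. By Heron's formula, this holds because the three numbers $\sqrt{\omega_\lambda}=\sqrt2\,|\sin(\xi\cdot\lambda/2)|$ satisfy the triangle inequalities.

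The second ingredient is a splitting of $g$ adapted to \eqref{hexa}. It is built from a function of the kind used in linear programming bounds for sphere packings \cite{CE}. Let $J_l$ denote the Bessel functions, let $j_0\approx2.405$ be the first zero of $J_0$, and set
$$f(s):=\frac{2J_0(j_0s)^2}{1-s^2}.$$
Then $f(0)=2$, $f\leq0$ on $[1,\infty)$ and $f(s)=O(s^{-3})$. Moreover $f(s_1)<0$, since the second zero of $J_0$ exceeds $2j_0$. We have Lommel's formula
$$\int_0^{j_0}J_0(k)J_0(ks)k\dd k=j_0J_1(j_0)\frac{J_0(j_0s)}{1-s^2}.$$
It shows that the Fourier transform of $f(|x|)$ on $\R^2$ is a positive multiple of the convolution of $J_0(|\xi|)\mathbf 1_{|\xi|\leq j_0}$ with the uniform measure on the circle $|\xi|=j_0$. This transform is thus nonnegative, is supported in $|\xi|\leq2j_0$, and vanishes at $0$. We set
$$M(s):=\frac1{s^2}\int_0^sf(t)t\dd t=-\frac1{s^2}\int_s^\infty f(t)t\dd t,\qquad\eta(x):=-\frac{M'(|x|)}{2\pi|x|}.$$
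Then $M(0)=1$, $M\geq0$ on $[1,\infty)$, $M(s)=O(s^{-3})$ and $sM'=f-2M$. The function $\eta$ is smooth, is $O(|x|^{-5})$, and has integral $1$. Now $f$ is a positive superposition of the functions $J_0(ks)$ with $0<k\leq2j_0$. Each of them contributes to $\eta$ the function $J_2(k|x|)/(2\pi|x|^2)$, whose Fourier transform is $\frac12(1-|\xi|^2/k^2)_+$. Hence $\hat\eta\geq0$, and $\hat\eta$ vanishes for $|\xi|\geq2j_0$, in particular on $\Lambda^*\setminus\{0\}$.

Let $g_\sharp:=g-g*\eta$. By Newton's theorem its radial derivative is $-M(s)/(2\pi s)$, so that
$$\partial_v^2g_\sharp(\lambda)=\frac{(4c_\lambda-1)M(|\lambda|)-c_\lambda f(|\lambda|)}{2\pi|\lambda|^2}.$$
The function $\partial_v^2(g_\infty-g_\sharp)$ is smooth and is $O(|x|^{-5})$. Its Fourier transform $(\chi-\hat\eta)(\xi\cdot v)^2/|\xi|^2$ is continuous, has compact support and vanishes on $\Lambda^*$. Poisson's formula gives
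$$q(\xi)=\sum_{\lambda\neq0}\omega_\lambda\,\partial_v^2g_\sharp(\lambda)+\sum_{k\in\Lambda^*}\hat\eta(\xi+k)\frac{((\xi+k)\cdot v)^2}{|\xi+k|^2}.$$
The last sum is nonnegative. We split $\Lambda\setminus\{0\}$ into regular hexagons and apply \eqref{hexa} to each of them. Since $M\geq0\geq f$ on $[s_1,\infty)$, we obtain
\begin{equation}\label{final}
q(\xi)\geq-\frac1{8\pi}\sum_{\lambda\neq0}(1-\cos\xi\cdot\lambda)\frac{f(|\lambda|)}{|\lambda|^2}.
\end{equation}
All the terms have the same sign, and those with $|\lambda|=s_1$ give \eqref{symb}.

Let us note that for $v\perp\xi$ and $\xi\to0$, \eqref{hexa} and \eqref{final} are equalities at leading order. Poisson's formula gives $\sum_{\lambda\neq0}f(|\lambda|)=-2$, so that $q(\xi)\sim|\xi|^2/(16\pi)$. This is Tkachenko's shear modulus, and it yields the wave speed stated in the introduction.

\medskip\noindent{\it Small discs.}
We now display the dependence on $r$. By the first step and Lemma~\ref{lem-screen}, we can fix $\kappa$ such that $\mathrm D^2E_\kappa^0[e,e]\geq c\|De\|^2$ at the lattice $\Lambda$. For $b\in\mathcal H$ we have $|b|=\|\nabla g*b\|_{L^2(\R^2)}$. Cutting off $\psi-\psi(0)$ at the scale $r$, we get
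\begin{equation}\label{small}
|\langle b,\psi\rangle|\leq Cr|b|\,\|\nabla\psi\|_{L^\infty(B_{2r})},
\end{equation}
with $C$ independent of $r$. The function $g_\kappa-g$ is smooth and $g_\kappa*\nu$ is radial. Hence the term $\lambda=0$ of $W_\kappa(\mathrm{Id},a)$ is a constant plus a quadratic form equal to $\frac12(1+O(r^2))|a|^2$. By \eqref{small}, the other terms add a constant, a linear form of norm $O(r)$ and a quadratic form of norm $O(r^2)$. Thus $|\mathsf a(\mathrm{Id})|=O(r)$. Using \eqref{small} again in the terms $\lambda\neq0$ of the Hessian, and the fact that $\nu$ is supported in $\overline{B_r}$, we obtain
$$\mathrm D^2E_\kappa^r(Z_{\mathrm{Id}})[z,z]=\mathrm D^2E_\kappa^0[e,e]+\|b\|^2+O(r)[z]^2,$$
uniformly in $\eps$. So \eqref{screen} holds for small $r$, and the identity matrix is stable by Lemma~\ref{lem-screen}. \qed

\end{document}
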